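\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\vf}{\mathbf{v}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Stable blowup beyond the ODE profile for nonlinear wave equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the ODE blowup is not the only stable blowup mechanism for the focusing wave equation. For every $1<p<2$ and all large dimensions, we construct an open set of data, without any symmetry, whose solutions blow up at the tip of a lightcone faster than the ODE rate. As an application of the same construction, we obtain an open set of data with unbounded solutions and no ODE blowup for the energy critical equation in dimensions $d\geq375$.
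\end{abstract}
\maketitle

\section{Introduction}
This paper is about singularities of real valued solutions to
\begin{equation}\label{eq:nlw}
\begin{cases}
(\partial_t^2-\Delta)u=\mu|u|^{p-1}u\\
u[0]=(u(0,.),\partial_tu(0,.))\text{ given}
\end{cases}
\end{equation}
on $\R^{1+d}$, with $p>1$ and $\mu=\pm1$. In the focusing case $\mu=1$ there is the ODE blowup
\[
u^T(t)=c_p(T-t)^{-\frac{2}{p-1}},\qquad c_p^{p-1}=\frac{2(p+1)}{(p-1)^2}.
\]
Up to symmetries, it is stable in backwards lightcones
\[
\Gamma_{T,x_*}:=\{(t,x):0\leq t<T,\ |x-x_*|\leq T-t\}.
\]
For the radial energy critical equation in dimensions $3\leq d\leq6$ this holds in the energy topology \cite{Don,DonRao,Wal}. In higher Sobolev norms it holds for all $d$ and $p$ without symmetry \cite{Ost}. These results are motivated by the expectation, supported by numerics \cite{BCT,GMS}, that $u^T$ describes generic blowup. The converse question is therefore whether any other kind of blowup is stable.

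We answer this question in high dimensions. From now on $p$ is not an integer and
\[
\mu=(-1)^{\lfloor p\rfloor+1}.
\]
In particular, the equation is focusing for $1<p<2$.

\begin{thm}\label{thm:main}
Let $\kappa$ and $d$ be natural numbers with
\begin{equation}\label{eq:gamma}
0<\gamma:=\frac{\kappa}{4}-p-\frac32\leq\frac{3}{2(p-1)},\qquad d\geq\binom{\kappa+3}{3}+\kappa.
\end{equation}
Then there exist $k\in\mathbb N$, $\eps_0>0$, and $\ff^*\in C_c^\infty\times C_c^\infty(\R^d)$ with the following property. Suppose that
\[
0<\eps<\eps_0,\qquad\|\ff-\ff^*\|_{H^k\times H^{k-1}(\R^d)}<\eps_0.
\]
Then there are $T\in(\frac12,\frac32)$, $x_*\in\R^d$, and $\omega\in\mathbb S^{d-1}$ such that Eq.~\eqref{eq:nlw} has a unique solution $u\in C^2(\Gamma_{T,x_*})$ with $u[0]=\eps\ff$. It satisfies
\begin{equation}\label{eq:asym}
u(t,x)\simeq\eps+\eps^p\left[T-t-\omega\cdot(x-x_*)+(T-t)^2\right]^{-\gamma}
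\end{equation}
for all $(t,x)\in\Gamma_{T,x_*}$ with $t\geq T-\frac14$.
\end{thm}

Some comments on this statement are in order.
\begin{itemize}
\item The data $\eps\ff$ form an open set. They have no symmetry and can be arbitrarily small.
\item As $t\to T$, the maximum of $u(t,.)$ over the section of the cone grows like $(T-t)^{-2\gamma}$. On the other hand, $\gamma<\frac2{p-1}$, so
\[
(T-t)^{\frac2{p-1}}u(t,x_*+(T-t)\xi)\to0\quad\text{for }|\xi|<1.
\]
Thus the singularity is not described by $u^T$ or by any of its Lorentz transforms.
\item For every $1<p<2$ we may take $\kappa=\lfloor4p+6+\frac6{p-1}\rfloor$. Then $2\gamma>\frac2{p-1}$, so the blowup is stable and \emph{faster than the ODE rate}.
\item The bracket in \eqref{eq:asym} is at most $\lambda$ on a part of the cone whose volume is comparable to $\lambda^{3(d+1)/4}$. Hence, the scale invariant Strichartz norm $L^{(d+1)(p-1)/2}(\Gamma_{T,x_*})$ of $u$ is infinite precisely when $\gamma=\frac3{2(p-1)}$. For each $\kappa\geq21$ this happens for one $p\in(1,2)$. For instance, $p=\frac74$ and $d\geq2045$ give the rate $(T-t)^{-4}$, whereas the ODE rate is $(T-t)^{-8/3}$. The choice $p=\frac52$, $\kappa=20$, $d\geq1791$ gives stable blowup of this type for the defocusing equation.
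\end{itemize}

Like the stability results for $u^T$ quoted above, Theorem \ref{thm:main} concerns a backwards lightcone. It does not exclude other singularities outside of that cone. For the energy critical equation we can rule out ODE blowup everywhere.

\begin{thm}\label{thm:critical}
Let $d\geq375$, $p=\frac{d+2}{d-2}$, and $\mu=1$. For some $k$ there is an open subset of $H^k\times H^{k-1}(\R^d)$, containing arbitrarily small smooth and compactly supported data, on which the following holds. The energy class solution $u$ of Eq.~\eqref{eq:nlw} is global and belongs to $L^{\frac{2(d+1)}{d-2}}(\R^{1+d})$, so ODE blowup occurs at no point. Nevertheless, there are $T,c>0$, depending on the data, such that
\[
\|u(t,.)\|_{L^\infty(\R^d)}\geq c\,(T-t)^{-\frac12+\frac8{d-2}}
\]
for all $t<T$ close to $T$.
\end{thm}

We add two remarks on the scope of these results.
\begin{itemize}
\item In Theorem \ref{thm:critical}, and whenever $\gamma<\frac3{2(p-1)}$, blowup means loss of boundedness. The scale invariant Strichartz norm stays finite in the cone.
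\item The mechanism needs both the high dimension and the limited smoothness of the nonlinearity at zero. We prove nothing about the genericity of $u^T$ in low dimensions or for odd integer powers.
\end{itemize}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
\begin{itemize}
\item We arrange that $u$ is positive in the cone, except at one point $P$ of its boundary. The nonlinearity is not smooth at $P$, and a weak singularity of order $p+\frac32$ travels from $P$ to the tip. If the zero set of $u$ touches the cone to fourth order in $\kappa$ angular directions, this singularity focuses at the tip and loses $\frac\kappa4$ derivatives. This explains the value of $\gamma$.
\item Such a contact imposes finitely many conditions on the Taylor expansion of $u$ at $P$. We construct a free wave for which the Poincar\'e group acts transversally on these conditions. After a perturbation of the data they can therefore be restored by moving the cone. This is the source of the stability.
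\item We decompose the solution into pieces supported in dyadic tubes around the ray from $P$ to the tip. Each piece is estimated by the energy on null planes, commuted with translations and null rotations. The resulting pointwise bounds have no loss, which lets us include the scale invariant case.
\item A fixed point argument determines the solution and the cone together. Finally, the fundamental solution yields the lower bound in \eqref{eq:asym}.
\end{itemize}

\subsection{Related results}
Merle and Zaag proved that the ODE rate is universal, in averaged norms, for subconformal powers \cite{MZ03}, and they classified the blowup profiles in one dimension \cite{MZ07}. Kadar and Li \cite{KL} established the stability of entire ODE blowup surfaces. Other blowup solutions of the focusing equation include the type II solutions of \cite{KST,Col} and the self similar solution of \cite{GS}. To our knowledge, the stability results in the literature for such solutions all have positive codimension. Real valued blowup for the defocusing equation was recently obtained by Cadiot, Ionescu, and Palasek \cite{CIP}, who raise the question of its stability. Theorem \ref{thm:critical} should also be compared with the regularity theorem of Shatah and Struwe \cite{SS} for the defocusing critical equation in dimensions $d\leq7$.

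The closest earlier work is that of Tao \cite{Tao}. He produced blowup for specially designed systems in dimensions $d\geq11$ by letting the nonlinearity create high frequencies which then focus, and he pointed out that such frequencies can arise near the zero set. That idea underlies our construction as well. The stability of degenerate caustics under versal unfoldings, and the loss of derivatives at them, are classical for linear waves \cite{Arn,Dui}. For nonlinear waves at caustics we refer to \cite{JMR}. Our pointwise estimates are an anisotropic version of Klainerman's vector field method \cite{Kla}.

\section{Null coordinates and a degenerate free wave}
We use the coordinates
\[
b=1-t-x_d,\qquad\eta=1-t+x_d,\qquad z=(z',z'')=(x_1,\dots,x_{d-1})\in\R^\kappa\times\R^{d-1-\kappa},
\]
in which $\Box:=\partial_t^2-\Delta=4\partial_b\partial_\eta-\Delta_z$. In $z_i,\partial_i$ and $z_l,\partial_l$, the index $i$ refers to $z'$ and the index $l$ to $z''$. Let
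\[
\Gamma:=\{b,\eta\geq0,\ b\eta\geq|z|^2,\ t\geq-1\}.
\]
The tip of this cone is $O=(0,0,0)$, and we let $P$ be the point $(b,\eta,z)=(0,1,0)$. Set
\[
a:=b-|z'|^2,\qquad y:=\eta-1.
\]
At $P$ we give the coordinates $a,y,z',z''$ the weights $1,\frac12,\frac14,\frac12$. At $O$ we give $b,\eta,z',z''$ the weights $1,\frac12,\frac34,\frac12$. The corresponding distances are
\[
\rho_P:=(a^2+y^4+|z'|^8+|z''|^4)^{\frac12},\qquad\rho_O:=(b^6+\eta^{12}+|z'|^8+|z''|^{12})^{\frac16}.
\]
On $\Gamma$ we have $\rho_O\simeq b+\eta^2$.

Let $\mathcal P$ be the span of the monomials in $(a,y,z)$ of weight less than $1$. These are
\[
(z')^\alpha\ \ (|\alpha|\leq3),\qquad y,\qquad yz_i,\qquad z_l,\qquad z_lz_i.
\]
We write $Jh\in\mathcal P$ for the corresponding part of the Taylor expansion of $h$ at $P$.

By \eqref{eq:gamma}, we can assign each of the monomials $(z')^\alpha$ with $|\alpha|\in\{2,3\}$ and $yz_i$ to its own index $l$. We call that monomial $q_l$ and put $q_l=0$ for the remaining $l$. For $K>0$ define
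\[
R:=y^2-|z'|^2+\sum_lz_lq_l,\qquad W:=b+Kb^2+R+\tfrac14\,b\,y\,\Delta_zR.
\]
Since $\Delta_zR$ is independent of $y$ and $\Delta_z^2R=0$, we have $\Box W=0$. Moreover, $JW=0$, and $W$ equals
\[
Q:=a+y^2+K|z'|^4-\tfrac\kappa2y|z'|^2+\sum_{\wt q_l=1/2}z_lq_l
\]
up to monomials of weight at least $\frac54$.

\begin{lem}\label{lem:W}
For large $K$ we have $W\simeq\rho_P$ on $\Gamma$, and $Q\simeq\rho_P$ on $\Gamma$ near $P$.
\end{lem}
\begin{proof}
On $\Gamma$ near $P$, the function $e:=b-|z|^2/\eta$ is nonnegative and
\[
a=e+|z''|^2-y|z'|^2+O(\rho_P^{3/2}).
\]
Hence, $\rho_P\simeq e+y^2+|z'|^4+|z''|^2$ and
\[
Q=e+y^2+|z''|^2+K|z'|^4+O\big((|y|+|z''|)|z'|^2\big)+O(\rho_P^{3/2}),
\]
where the first error term does not depend on $K$. This proves both claims near $P$ once $K$ is large.

On $\Gamma\cap\{b=0\}$ we have $z=0$ and $W=y^2$. So $W>0$ in a neighbourhood of $\{b=0\}$ in $\Gamma$, with $P$ removed. Increasing $K$ preserves this and makes $W$ positive on the rest of $\Gamma$.
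\end{proof}
We fix such a $K$. The next lemma is the reason for the terms $z_lq_l$.

\begin{lem}\label{lem:transversal}
For $h$ close to $W$ in $C^5$ near $P$ and small $\pi\in\mathcal P$, there is a Poincar\'e transformation $\Lambda(h,\pi)$ such that $J(h\circ\Lambda(h,\pi))=\pi$. It depends continuously on $(h,\pi)$, and $\Lambda(W,0)$ is the identity.
\end{lem}
\begin{proof}
By the implicit function theorem it suffices to show that $Y\mapsto J(YW)$ maps the Killing fields of Minkowski space onto $\mathcal P$. Modulo terms of weight at least $1$,
\begin{align*}
\partial_lW&\equiv q_l,&(\eta\partial_l+2z_l\partial_b)W&\equiv2z_l+q_l,\\
(z_l\partial_i-z_i\partial_l)W&\equiv-2z_lz_i-z_iq_l,&\partial_iW&\equiv-2z_i+\textstyle\sum_lz_l\partial_iq_l,\\
\partial_\eta W&\equiv2y-\tfrac\kappa2|z'|^2+\textstyle\sum_lz_l\partial_yq_l,&\partial_bW&\equiv1+2K|z'|^2-\tfrac\kappa2y.
\end{align*}
Read in order, these relations show that the range contains all $q_l$, then $z_l$, $z_lz_i$, $z_i$, $y$, and $1$.
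\end{proof}

\section{Linear estimates}
\subsection{Tubes}
For $\theta=(\theta',\theta'')\in\R^{d-1}$ let
\[
\ell_\theta:=b-2\theta\cdot z+|\theta|^2\eta,\qquad\Phi(\theta):=|\theta'|^4+|\theta''|^2.
\]
Each $\ell_\theta$ is nonnegative on $\Gamma$ and, like $\eta$, nonincreasing along future directed causal curves. Define
\begin{align*}
D&:=\{\eta>-\tfrac12,\ \inf_\theta(\ell_\theta+\Phi(\theta))>0\},\\
\T_\lambda&:=D\cap\{\eta\leq\tfrac32,\ \ell_\theta+2\Phi(\theta)\leq4\lambda\text{ for some }\theta\}.
\end{align*}
The set $D$ is open and convex. It contains the interior of $\Gamma$ and the causal past of each of its points. The tube $\T_\lambda$ contains the causal future, within $D$, of each of its points. Taking $\theta=(z',0)$ and $\theta=0$ shows that, for small $\lambda$,
\begin{equation}\label{eq:balls}
D\cap\big(\{\rho_P\leq\lambda\}\cup\{\rho_O\leq\lambda\}\big)\subset\T_\lambda.
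\end{equation}

Set $L=L_\lambda(\eta):=|\eta|+\lambda^{1/2}$. On each null plane $\{\eta=\text{const}\}$ we introduce coordinates $(B,\zeta)$ by
\[
b=\lambda B+\frac{|z'|^2}{L},\qquad z'=\lambda^{\frac14}L\zeta',\qquad z''=\lambda^{\frac12}\zeta''.
\]

\begin{lem}\label{lem:geometry}
There are constants $C_1,C_2,C_3$ such that the following holds for small $\lambda$. On $\T_\lambda$ we have $\eta\in I_\lambda:=[-C_1\lambda^{1/2},2]$. For $\eta\in I_\lambda$, the section of $\T_\lambda$ lies in the section
\[
\Omega_\lambda(\eta):=D\cap\{|\zeta|<C_2,\ B<C_3\}.
\]
In the coordinates $(B,\zeta)$, the sets $\Omega_\lambda(\eta)$ are bounded Lipschitz domains, uniformly in $\lambda$ and $\eta$. On them,
\begin{equation}\label{eq:dist}
\rho_P\lesssim\lambda+y^2,\qquad\rho_O\lesssim\lambda+\eta^2\simeq L^2.
\end{equation}
\end{lem}
\begin{proof}
Take a point of $\T_\lambda$ and an associated $\theta$. Since $\ell_\theta+\Phi(\theta)>0$, we have $\Phi(\theta)\leq4\lambda$ and $\ell_\theta\leq4\lambda$. If $\Phi(h)\leq\lambda$, then
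\[
\ell_\theta\mp2h\cdot(z-\eta\theta)+\eta|h|^2=\ell_{\theta\pm h}>-\Phi(\theta\pm h)\geq-C\lambda.
\]
Thus $2|h\cdot(z-\eta\theta)|\leq C\lambda+\eta|h|^2$. Choosing $h=(h',0)$ with $|h'|=\lambda^{1/4}$ gives $\eta\geq-C_1\lambda^{1/2}$ and $|\zeta'|\lesssim1$. Choosing $h=(0,h'')$ with $|h''|=\lambda^{1/2}$ gives $|\zeta''|\lesssim1$.

Next, write $\theta=(\lambda^{1/4}\vartheta',\lambda^{1/2}\vartheta'')$ and $c_\eta:=\lambda^{-1/2}(L-\eta)$, so that $c_\eta\simeq1$ on $I_\lambda$. Then
\[
\lambda^{-1}\ell_\theta=B+\lambda^{-\frac12}L|\zeta'-\vartheta'|^2-c_\eta|\vartheta'|^2-2\vartheta''\cdot\zeta''+\eta|\vartheta''|^2.
\]
This shows that $B\lesssim1$ on $\T_\lambda$. It also shows that the section of $D$ is given by
\[
B>\frac{|\zeta''|^2}{1+\eta}-\min_h\left[\lambda^{-\frac12}L|h|^2+|\zeta'+h|^4-c_\eta|\zeta'+h|^2\right].
\]
For bounded $\zeta'$ the minimum is attained at a bounded $h$. So the right hand side is bounded and Lipschitz on $\{|\zeta|<C_2\}$, uniformly in $\lambda$ and $\eta$, and it remains to take $C_3$ large.

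Finally, on $\Omega_\lambda(\eta)$ we have $b=O(\lambda+\lambda^{1/2}L)$ and $a=O(\lambda+\lambda^{1/2}|1-L|)$. Together with the bounds on $z$, this gives \eqref{eq:dist}.
\end{proof}

\subsection{Commuted energy estimates}
Consider the Killing fields
\[
\partial_b,\qquad\partial_\eta,\qquad\partial_i,\qquad\partial_l,\qquad\eta\partial_i+2z_i\partial_b,
\]
to which we assign the orders $1,\frac12,\frac34,\frac12,\frac14$. For a word $Z^\alpha$ of length $|\alpha|$ in these fields, let $\nu=\nu(\alpha)\geq|\alpha|/4$ be the sum of the orders, and put $Z_\lambda^\alpha:=\lambda^\nu Z^\alpha$.

Each field lowers the weight at $O$ by exactly its order. In the coordinates $(a,y,z)$, the third and fifth fields become $\partial_i-2z_i\partial_a$ and $\eta\partial_i-2yz_i\partial_a$. So each field lowers the weight at $P$ by at most its order. Consequently, in these coordinates,
\begin{equation}\label{eq:symbol}
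Z^\alpha=\sum_{|\beta|\leq|\alpha|}c_\beta\partial^\beta,\qquad|c_\beta|\lesssim r^{\wt\beta-\nu}\quad\text{where }\rho_P\lesssim r\lesssim1.
\end{equation}
It also follows that, for $\rho\in\{\rho_P,\rho_O\}$, we have $|Z_\lambda^\alpha\rho|\lesssim\rho$ wherever $\lambda\lesssim\rho\lesssim1$.

With $N:=5d$, define
\[
\|h\|_{\lambda,\eta}:=\sum_{|\alpha|\leq N}\|Z_\lambda^\alpha h\|_{L^2(\Omega_\lambda(\eta),\,dB\,d\zeta)}.
\]
On a fixed null plane,
\[
\partial_B=\lambda\partial_b,\qquad\partial_{\zeta_i}=\lambda^{\frac14}(\eta\partial_i+2z_i\partial_b)+c_\eta\lambda^{\frac34}\partial_i,\qquad\partial_{\zeta_l}=\lambda^{\frac12}\partial_l.
\]
Therefore, Lemma \ref{lem:geometry} and the Sobolev inequality yield
\begin{equation}\label{eq:sobolev}
\sup_{\Omega_\lambda(\eta)}|Z_\lambda^\alpha h|\lesssim\|h\|_{\lambda,\eta}\qquad\text{for }|\alpha|\leq4d.
\end{equation}
Put $m:=p+\frac32$, so that $\gamma=\frac\kappa4-m$. For functions on $D$ which vanish outside of $\T_\lambda$, we set
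\[
\nn{v}_\lambda:=\sup_{\eta\in I_\lambda}\lambda^{-m}L^{\frac\kappa2}\|v\|_{\lambda,\eta},\qquad[S]_\lambda:=\lambda^{1-m}\int_{I_\lambda}L^{\frac\kappa2}\|S\|_{\lambda,\eta}\,d\eta.
\]
We denote by $\Box^{-1}S$ the restriction to $D$ of the retarded solution whose source is $S$, extended by zero.

\begin{lem}\label{lem:energy}
If $S$ vanishes outside of $\T_\lambda$, then so does $\Box^{-1}S$, and
\[
\nn{\Box^{-1}S}_\lambda\lesssim[S]_\lambda.
\]
\end{lem}
\begin{proof}
The first claim is finite speed of propagation. Since $D$ contains the past of its points, $\Box^{-1}$ commutes with $Z_\lambda^\alpha$ on $D$. For $v=\Box^{-1}S$, the energy inequality for the null multiplier $\partial_b$ gives
\[
\|\partial_bZ_\lambda^\alpha v\|_{L^2(D_\eta,\,db\,dz)}\lesssim\int_\eta^2\|Z_\lambda^\alpha S\|_{L^2(D_{\eta'},\,db\,dz)}\,d\eta',
\]
where $D_\eta$ is the section of $D$. On each line in the $b$ direction, $v$ is supported in an interval of length $O(\lambda)$ and vanishes beyond its upper end. Hence, $\|Z_\lambda^\alpha v\|_{L^2}\lesssim\lambda\|\partial_bZ_\lambda^\alpha v\|_{L^2}$. The claim now follows from
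\begin{equation}\label{eq:jacobian}
db\,dz=\lambda^{1+\frac\kappa4+\frac{d-1-\kappa}2}L^\kappa\,dB\,d\zeta.\qedhere
\end{equation}
\end{proof}

We fix $\lambda_0$ so small that the above applies, that $Q\simeq\rho_P$ on $\Gamma\cap\{\rho_P\leq\lambda_0\}$, that the two sets in \eqref{eq:balls} are disjoint, and that $t>\frac18$ on $\T_{\lambda_0}$. Let $\lambda_j:=2^{-j}\lambda_0$. From now on a subscript $j$ stands for $\lambda_j$.

For a sequence $\vf=(v_j)_{j\geq0}$ with $v_j$ vanishing outside of $\T_j$, we put $\nn{\vf}:=\sup_j\nn{v_j}_j$. If this is finite, then $v_j\in C^{4d-1}(\overline D)$ by \eqref{eq:sobolev} and the convexity of $D$. In particular, $Jv_j$ is defined. We need to measure each piece at the other scales.

\begin{lem}\label{lem:scales}
Let $\nn{\vf}\leq1$ and $\eta\in I_j$. Then
\begin{equation}\label{eq:coarse}
\|v_n\|_{j,\eta}\lesssim\lambda_n^mL_n^{-\frac\kappa2}\qquad\text{for }n\leq j.
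\end{equation}
If in addition $|y|\leq\frac12$ and $r:=\lambda_j+y^2$, then
\begin{equation}\label{eq:jets}
\|v_n-Jv_n\|_{j,\eta}\lesssim\lambda_n^{m-1}r\quad\text{for }n\leq j,\qquad\|Jv_n\|_{j,\eta}\lesssim\lambda_n^{m-1}r\quad\text{for }n\geq j.
\end{equation}
Moreover, for $v=\sum_nv_n$ and $Jv=\sum_nJv_n$ we have, on $D$,
\begin{equation}\label{eq:pointwise}
|v|\lesssim\rho_O^{-\gamma},\qquad|v-Jv|\lesssim\rho_P\quad\text{if }|y|\leq\tfrac12\text{ and }\rho_P\lesssim1.
\end{equation}
\end{lem}
\begin{proof}
For words of length at most $3d$, \eqref{eq:coarse} follows from \eqref{eq:sobolev} at the scale $\lambda_n$. The Jacobians \eqref{eq:jacobian} at the two scales differ by a factor of at most $(\lambda_n/\lambda_j)^d$. Thus, for $3d\leq|\alpha|\leq N$,
\begin{equation}\label{eq:long}
\|Z_j^\alpha v_n\|_{L^2(\Omega_j(\eta),\,dB\,d\zeta)}\lesssim\Big(\frac{\lambda_j}{\lambda_n}\Big)^{\frac{|\alpha|}4-\frac d2}\lambda_n^mL_n^{-\frac\kappa2}\leq\lambda_j\lambda_n^{m-1}L_n^{-\frac\kappa2}.
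\end{equation}
This proves \eqref{eq:coarse}.

The derivative in $z_i$ at fixed $a$ equals $(\eta\partial_i+2z_i\partial_b)-y\partial_i$. Hence, in the coordinates $(a,y,z)$ and for $|\beta|\leq4d$,
\[
|\partial^\beta v_n|\lesssim\lambda_n^{m-\wt\beta}\qquad\text{on }D\cap\{\rho_P\lesssim\lambda_n,\ |y|\leq\tfrac12\}.
\]
So a monomial of weight $s<1$ has a coefficient of size $O(\lambda_n^{m-s})$ in $Jv_n$. By \eqref{eq:dist} and \eqref{eq:symbol}, the monomial itself has norm $O(r^s)$. Therefore $\|Jv_n\|_{j,\eta}\lesssim\lambda_n^{m-1}r$ whenever $\lambda_n\leq r$. Together with \eqref{eq:coarse}, this proves \eqref{eq:jets} in that case.

Let $\lambda_n>r$. Near $P$, the domain $D$ is given by $a>\varphi(y,z)$, where $\varphi$ is smooth and $J\varphi=0$. After the weighted dilation by $\lambda_n$, it is therefore the region above a graph with uniformly bounded derivatives. Taylor's theorem gives
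\[
|\partial^\beta(v_n-Jv_n)|\lesssim\lambda_n^{m-1}r^{1-\wt\beta}\qquad\text{on }D\cap\{\rho_P\lesssim r\},\quad|\beta|\leq3d.
\]
By \eqref{eq:symbol}, this handles the words of length at most $3d$. For longer words we use \eqref{eq:long} and $|Z_j^\alpha Jv_n|\lesssim\lambda_n^{m-1}\lambda_j$.

For the first bound in \eqref{eq:pointwise}, recall that $L_n^2\gtrsim\max\{\lambda_n,\rho_O\}$ on $\T_n$. Thus
\begin{equation}\label{eq:sum}
|v|\lesssim\sum_n\lambda_n^m\max\{\lambda_n,\rho_O\}^{-\frac\kappa4}\lesssim\rho_O^{m-\frac\kappa4}=\rho_O^{-\gamma}.
\end{equation}
For the second bound, the terms with $\lambda_n\geq\rho_P$ are $O(\lambda_n^{m-1}\rho_P)$ by \eqref{eq:balls}, \eqref{eq:sobolev}, and \eqref{eq:jets}, applied with $\lambda_j\simeq\rho_P$. For the other terms, $v_n$ and $Jv_n$ obey this bound separately.
\end{proof}

\subsection{The leading term}
Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. In the interior of $\Gamma$ define
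\[
V:=\Box^{-1}\big[(1-\chi(\rho_P/\lambda_0))\,Q^p\big].
\]
Only the values of the source inside $\Gamma$ enter, and there $Q>0$ on its support.

\begin{lem}\label{lem:V}
There are $c,C,r_0>0$ such that $\mu V\geq c\rho_O^{-\gamma}-C$ in the interior of $\Gamma\cap\{\rho_O\leq r_0\}$.
\end{lem}
\begin{proof}
If $d$ is even, we add one variable to $z''$, on which the source does not depend. So we may work in $2n+1$ space dimensions, where $n=\lfloor d/2\rfloor>p+2$. The retarded fundamental solution is then a positive multiple of $\delta_0^{(n-1)}(t^2-|x|^2)$ on $t>0$.

Let $X=(b_X,\eta_X,z_X)$ be an interior point of $\Gamma$ with $\lambda:=\rho_O(X)$ small. Integrating in $b$, we find
\[
V(X)=c_n\iint(\eta-\eta_X)^{-n}(-\partial_b)^{n-1}\big[(1-\chi(\rho_P/\lambda_0))Q^p\big]\Big|_{b=b_X+\frac{|z-z_X|^2}{\eta-\eta_X}}\,dz\,d\eta
\]
with $c_n>0$. The source is evaluated inside $\Gamma$, and $\eta-\eta_X\simeq1$ on its support. Terms in which the cutoff is differentiated are supported where $Q\simeq\lambda_0$, so they are $O(1)$. Since $\partial_bQ=1$,
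\[
(-\partial_b)^{n-1}Q^p=(-p)(1-p)\cdots(n-2-p)\,Q^{p+1-n}.
\]
The coefficient has exactly $\lfloor p\rfloor+1$ negative factors, so its sign is $\mu$.

It remains to bound the integral of the positive function $Q^{p+1-n}$ from below. We restrict it to
\[
|y|\leq\lambda^{\frac12},\qquad|z'|\leq\lambda^{\frac14},\qquad|z''|\leq\lambda^{\frac12}.
\]
Since $b_X\leq\lambda$, $\eta_X\leq\lambda^{1/2}$, and $|z_X|\leq\lambda^{3/4}$, we have $a=O(\lambda)$ and $Q\lesssim\lambda$ on this set. Its contribution is therefore at least a constant times
\[
\lambda^{p+1-n}\lambda^{\frac12+\frac\kappa4+\frac{2n-\kappa}2}=\lambda^{-\gamma}.\qedhere
\]
\end{proof}

\section{Nonlinear theory}
With $u=\eps w$ and $\delta:=\mu\eps^{p-1}$, Eq.~\eqref{eq:nlw} becomes
\[
\Box w=\delta F(w),\qquad F(w):=|w|^{p-1}w.
\]
Below, $o(1)$ denotes a quantity that tends to zero as $\eps_0\to0$, uniformly in $\eps$, $\ff$, and $j$.

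Let $\ff^*$ be $W[0]$, multiplied by a smooth cutoff that equals $1$ for $|x|\leq20$. Choose $\psi\in C_c^\infty(\{W>0\})$, supported in $\{|t|<2,\ |x|<10\}$ and equal to $1$ near $\Gamma\cap\{\rho_P\geq\lambda_0/2\}$. Consider the auxiliary problem
\[
\Box U=\delta H,\qquad H:=\psi F(U),\qquad U[0]=\ff.
\]
The nonlinearity is smooth as long as $U$ is positive on the support of $\psi$. For large $k$ and small $\eps_0$, the standard Sobolev theory therefore gives a solution with
\[
U=W+o(1)\quad\text{in }C^{N+6}(\{|t|\leq2,\ |x|\leq10\}).
\]

The expected size of $w$ is
\[
M:=\rho_P\big(1+|\delta|\rho_O^{-\gamma}\big).
\]
By Lemmas \ref{lem:W} and \ref{lem:V}, we can fix $c_0>0$ such that, for small $\delta$ and in the interior of $\Gamma$,
\begin{equation}\label{eq:c0}
W\geq4c_0\rho_P,\qquad Q\geq4c_0\rho_P\ \text{ if }\rho_P\leq\lambda_0,\qquad W+\delta V\geq4c_0M\ \text{ if }\rho_O\leq r_0.
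\end{equation}
Take $G\in C^\infty(\R)$ with $G(s)=s^p$ for $s\geq c_0$, and set
\[
\widetilde F(w):=M^pG(w/M).
\]
Thus $\widetilde F(w)=F(w)$ wherever $w\geq c_0M$. We first solve the equation with $\widetilde F$ in place of $F$.

Let $\chi_j:=\chi(\rho_P/\lambda_j)\chi(\rho_O/\lambda_j)$. Then $\chi_{j+1}-\chi_j=\phi_j^P+\phi_j^O$, where
\[
\phi_j^P:=\chi(\rho_P/\lambda_{j+1})-\chi(\rho_P/\lambda_j)
\]
and $\phi_j^O$ is defined in the same way with $\rho_O$.

Let $A\geq1$ be a constant to be chosen. We choose $\eps_0$ after $A$, and $o(1)$ may depend on $A$. Given a sequence with $\nn{\vf}\leq A|\delta|$, we use Lemma \ref{lem:transversal} to define
\[
\Lambda:=\Lambda(U,-Jv),\qquad w_j:=U\circ\Lambda+\sum_{n<j}v_n,\qquad w:=U\circ\Lambda+v.
\]
Then $\Lambda$ is within $o(1)$ of the identity, and $Jw=0$. Finally, define the sources
\[
S_j:=\chi_{j+1}\widetilde F(w_{j+1})-\chi_j\widetilde F(w_j)-\mathbf 1_{j=0}\,(1-\chi_0)\,H\circ\Lambda.
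\]
By \eqref{eq:balls}, $S_j$ vanishes outside of $\T_j$.

\begin{lem}\label{lem:source}
With implicit constants independent of $A$,
\[
[\phi_j^P\widetilde F(Q)]_j\lesssim1,\qquad[S_j-\phi_j^P\widetilde F(Q)]_j\lesssim\lambda_j^{\frac14}+o(1).
\]
\end{lem}
\begin{proof}
Let
\[
M_j(\eta):=(\lambda_j+y^2)\big(1+|\delta|(\lambda_j+\eta^2)^{-\gamma}\big).
\]
By \eqref{eq:dist}, on $\Omega_j(\eta)\cap\operatorname{supp}\chi_{j+1}$ we have $M\simeq M_j(\eta)$ and $|Z_j^\alpha M|\lesssim M$. The $Z_j$ derivatives of the cutoffs are bounded. When we apply the chain and product rules, at most one factor carries more than $N/2$ derivatives, and \eqref{eq:sobolev} controls all the others. So if $h$ and $\tilde h$ have norm $\|.\|_{j,\eta}$ at most $EM_j$, and $\phi\in\{\chi_{j+1},\phi_j^P,\phi_j^O\}$, then
\begin{equation}\label{eq:moser}
\|\phi\widetilde F(h)\|_{j,\eta}\lesssim_EM_j^p,\qquad\|\phi(\widetilde F(h)-\widetilde F(\tilde h))\|_{j,\eta}\lesssim_EM_j^{p-1}\|h-\tilde h\|_{j,\eta}.
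\end{equation}

Since $Jw=0$, we can write
\[
w_j=(w_0-Jw_0)+\sum_{n<j}(v_n-Jv_n)-\sum_{n\geq j}Jv_n.
\]
For $|y|\leq\frac12$ we estimate this by \eqref{eq:symbol} and \eqref{eq:jets}. For $|y|\geq\frac12$ we sum \eqref{eq:coarse} instead. Recalling that $w_0=W+o(1)$, we obtain
\begin{align}
\|w_j\|_{j,\eta}+\|v_j\|_{j,\eta}&\lesssim(\lambda_j+y^2)\big(1+A|\delta|(\lambda_j+\eta^2)^{-\gamma}\big),\label{eq:wj}\\
\|w_j-Q\|_{j,\eta}&\lesssim(\lambda_j^{\frac14}+o(1))\lambda_j\qquad\text{if }|y|\leq\lambda_j^{\frac12}.\label{eq:wjQ}
\end{align}
We now treat the terms in
\[
S_j=\phi_j^P\widetilde F(w_j)+\phi_j^O\widetilde F(w_j)+\chi_{j+1}\big(\widetilde F(w_j+v_j)-\widetilde F(w_j)\big)-\mathbf 1_{j=0}(1-\chi_0)H\circ\Lambda.
\]

The first term is supported in $|y|\leq\lambda_j^{1/2}$. There $L\simeq1$ and $M_j\simeq\lambda_j$, and $E$ can be taken independent of $A$. Since $1-m+\frac12+p=0$, \eqref{eq:moser} and \eqref{eq:wjQ} give
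\[
[\phi_j^P\widetilde F(Q)]_j\lesssim1,\qquad[\phi_j^P(\widetilde F(w_j)-\widetilde F(Q))]_j\lesssim\lambda_j^{\frac14}+o(1).
\]

The second term is supported in $|\eta|\leq\lambda_j^{1/2}$. Using $\gamma(p-1)\leq\frac32$, we get
\[
[\phi_j^O\widetilde F(w_j)]_j\lesssim_E\lambda_j^{\frac32+\gamma}(1+|\delta|\lambda_j^{-\gamma})^p\lesssim\lambda_j^{\frac32+\gamma}+|\delta|^p.
\]
If $A|\delta|\lambda_j^{-\gamma}\leq1$, then $E$ is independent of $A$ by \eqref{eq:wj}. Otherwise $\lambda_j=o(1)$, and the whole bound is $o(1)$.

For the third term, \eqref{eq:moser} bounds $[.]_j$ by
\[
C_A|\delta|\,\lambda_j\int_{I_j}M_j^{p-1}\,d\eta\lesssim C_A|\delta|\,\lambda_j\int_\R(\lambda_j+\eta^2)^{-\frac32}\,d\eta=o(1).
\]
The last term occurs only for $j=0$ and is $O(1)$. This is admissible because $\lambda_0$ is fixed.
\end{proof}

\begin{lem}\label{lem:fixed}
For a suitable $A$ and small $\eps_0$, there is a sequence with $\nn{\vf}\leq A|\delta|$ such that $v_j=\delta\Box^{-1}S_j$ for all $j$. The associated $w$ belongs to $C^2(\Gamma\setminus\{O\})$ and satisfies $\Box w=\delta\widetilde F(w)$ in the interior of $\Gamma$.
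\end{lem}
\begin{proof}
By Lemmas \ref{lem:energy} and \ref{lem:source}, $\nn{\delta\Box^{-1}S_j}_j\leq(C+o(1))|\delta|$ with $C$ independent of $A$. So for $A=C+1$ the map $\vf\mapsto(\delta\Box^{-1}S_j)_j$ preserves the ball $\{\nn{\vf}\leq A|\delta|\}$.

This ball is convex. By the Arzel\`a--Ascoli theorem and weak lower semicontinuity, it is compact in the product topology of $\prod_jC^4(\overline D)$. The map is continuous in that topology. Indeed, the series for $Jv$ converges uniformly on the ball, so $\Lambda$ depends continuously on $\vf$. Hence, convergence of $\vf$ implies uniform convergence of each $S_j$. Then $\Box^{-1}S_j$ converges in the sense of distributions and, by compactness, in $C^4$. The Schauder--Tychonoff theorem yields a fixed point.

By \eqref{eq:dist} and \eqref{eq:sobolev}, derivatives of $v_j$ of order at most two are $O(\lambda_j^{m-2}\rho_O^{-\kappa/4})$. As $m>2$, it follows that $w\in C^2(\Gamma\setminus\{O\})$.

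On $\Gamma\cap\operatorname{supp}\chi_0$ we have $\psi\circ\Lambda=1$ and, by \eqref{eq:c0}, $w_0\geq c_0M$. Thus $\chi_0\widetilde F(w_0)=\chi_0H\circ\Lambda$ on $\Gamma$. Near an interior point of $\Gamma$, only finitely many $v_j$ and $S_j$ are nonzero, and the sum telescopes to
\[
\sum_jS_j=\widetilde F(w)-H\circ\Lambda.
\]
Since $\Box w_0=\delta H\circ\Lambda$, the equation follows.
\end{proof}

It remains to remove the truncation.

\begin{lem}\label{lem:positive}
For small $\eps_0$ we have $c_0M\leq w\lesssim M$ on $\Gamma\setminus\{O\}$.
\end{lem}
\begin{proof}
By continuity, it suffices to consider interior points. Where $\rho_O\geq r_0$, the identity $Jw=0$ and \eqref{eq:pointwise} give $w=W+o(1)\rho_P$. Also $M=(1+o(1))\rho_P$ there, so the claim follows from \eqref{eq:c0}.

Let $\rho_O\leq r_0$. The upper bound is contained in \eqref{eq:pointwise}. By \eqref{eq:c0}, $\widetilde F(Q)=Q^p$ on $\Gamma\cap\{\rho_P\leq\lambda_0\}$. Moreover, $\sum_j\phi_j^P=1-\chi(\rho_P/\lambda_0)$ away from $P$. Hence,
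\[
w=w_0+\delta V+\sum_jE_j,\qquad E_j:=\delta\Box^{-1}\big(S_j-\phi_j^P\widetilde F(Q)\big).
\]
Let $\gamma':=\min\{\frac14,\frac\gamma2\}$. Lemmas \ref{lem:energy} and \ref{lem:source} give $\nn{E_j}_j\lesssim|\delta|(\lambda_j^{\gamma'}+o(1))$. Summing as in \eqref{eq:sum}, we obtain
\[
\sum_j|E_j|\lesssim|\delta|\rho_O^{\gamma'-\gamma}+o(1)|\delta|\rho_O^{-\gamma}=o(1)M.
\]
In the last step we used
\[
|\delta|\rho_O^{\gamma'-\gamma}=|\delta|^{\gamma'/\gamma}\big(|\delta|\rho_O^{-\gamma}\big)^{1-\gamma'/\gamma}.
\]
So $w=W+\delta V+o(1)M$, and \eqref{eq:c0} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:fixed} and \ref{lem:positive}, $w$ is a classical solution of $\Box w=\delta F(w)$ on $\Gamma\setminus\{O\}$. Set
\[
u:=\eps\,w\circ\Lambda^{-1},\qquad(T,x_*):=\Lambda(O).
\]
Then $u$ solves Eq.~\eqref{eq:nlw} on $\Gamma_{T,x_*}$. Since $v$ vanishes for $t\leq\frac18$ and $\Lambda$ is close to the identity, $u=\eps U$ near $t=0$. Thus $u[0]=\eps\ff$. As $F\in C^1$, uniqueness follows from the energy inequality.

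For $t\geq T-\frac14$ we have $\rho_P\circ\Lambda^{-1}\simeq1$ in the cone, and therefore
\[
u\simeq\eps+\eps^p(\rho_O\circ\Lambda^{-1})^{-\gamma}.
\]
On $\Gamma$ we have $\rho_O\simeq b+(b+\eta)^2$. The null function $b\circ\Lambda^{-1}$ is a multiple, close to one, of $T-t-\omega\cdot(x-x_*)$ for some unit vector $\omega$. Also $(b+\eta)\circ\Lambda^{-1}\simeq T-t$ in the cone. This proves \eqref{eq:asym}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Take $\kappa=11$. Then $\binom{14}3+11=375$ and $\gamma=\frac54-p\in(0,\frac14)$, so Theorem \ref{thm:main} applies, with $2\gamma=\frac12-\frac8{d-2}$.

Data that are small in $\dot H^1\times L^2$ have a global energy class solution $\tilde u\in L^{\frac{2(d+1)}{d-2}}(\R^{1+d})$, see \cite{LS,BCLPZ}. After decreasing $\eps_0$, this covers the data of Theorem \ref{thm:main}. On any truncation of $\Gamma_{T,x_*}$ to $t\leq T'<T$, the difference $h=\tilde u-u$ has zero data and satisfies
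\[
|\Box h|\leq q|h|,\qquad q\lesssim|u|^{\frac4{d-2}}+|\tilde u|^{\frac4{d-2}}\in L^{\frac{d+1}2}.
\]
We apply the Strichartz estimate
\[
\|\Box^{-1}S\|_{L^{\frac{2(d+1)}{d-1}}}\lesssim\|S\|_{L^{\frac{2(d+1)}{d+3}}}
\]
and H\"older's inequality on consecutive time intervals on which the norm of $q$ is small. This gives $h=0$, and the lower bound follows from \eqref{eq:asym}.

Finally, the norm $L^{\frac{2(d+1)}{d-2}}$ is scale invariant and finite. So the rescalings of $\tilde u$ about any point converge to zero locally in this norm, which excludes ODE blowup.
\end{proof}

\end{document}
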